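# Beyond the Kim–Sarnak and Luo–Rudnick–Sarnak exponents for each cusp form

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a unitary cuspidal automorphic representation of $\mathrm{GL}_2$ over a number field. We prove that there is $\delta>0$ such that $\pi$ satisfies the Ramanujan–Selberg bound with exponent $7/64-\delta$ at every place. One can take $\delta\gg 1/\log\log C(\pi)$, where $C(\pi)$ is the analytic conductor. We obtain the same improvement of the best known exponent for every $\mathrm{GL}_n$. The proof uses base change along a Golod–Shafarevich tower, which turns a constant saving in the mean absolute value of Kloosterman sums into a power saving.

## 1. Introduction

Let $F$ be a number field and $\pi$ a unitary cuspidal automorphic representation of $\mathrm{GL}_n(\mathbb A_F)$. Each $\pi_v$ is fully induced from representations $\tau_j|\det|^{\sigma_j}$, with $\tau_j$ tempered and $\sigma_j$ real. We call the $\sigma_j$ the *exponents* and put $\theta(\pi_v)=\max_j|\sigma_j|$. The generalized Ramanujan conjecture, which includes Selberg's eigenvalue conjecture, asserts that $\theta(\pi_v)=0$.

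For Hilbert modular groups, Bruggeman and Miatello [BM] showed that violations of the conjecture have weighted density zero. Here we study individual forms. The conjecture is known for special classes, such as holomorphic modular forms. In general, the best known bound is $\theta(\pi_v)\le\theta_n$, where

$$\theta_2=\frac7{64},\qquad \theta_3=\frac5{14},\qquad \theta_4=\frac9{22},\qquad \theta_n=\frac12-\frac1{n^2+1}\quad(n\ge5).$$

The first three bounds are due to Kim and Sarnak [K2, Appendix 2] over $\mathbb Q$, and to Blomer and Brumley [BB] over number fields. The last, which is valid for all $n$, is due to Luo, Rudnick and Sarnak [LRS], and to Müller and Speh [MS] at ramified places. The exponent $7/64$ is still quoted as the record in 2026 [AH, BP]. To my knowledge, no smaller exponent was known even for a single Maass cusp form on $\mathrm{SL}_2(\mathbb Z)$.

**Theorem 1.** *Let $n\ge2$ and let $F$ be a number field. There is $c=c(n,F)>0$ such that, for every unitary cuspidal automorphic representation $\pi$ of $\mathrm{GL}_n(\mathbb A_F)$ and every place $v$ of $F$,*

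$$\theta(\pi_v)\le\theta_n-\frac{c}{\log\log(C(\pi)+16)}.$$

The saving does not depend on $v$, so it is a power saving for Hecke eigenvalues.

**Corollary 2.** *For every Hecke–Maass newform $f$ there is $\delta>0$ such that*

$$|\lambda_f(r)|\le d(r)\,r^{7/64-\delta}\qquad\text{for all }r\ge1,$$

*where $d(r)$ is the divisor function.*

**Corollary 3.** *There is an absolute $c>0$ such that every congruence subgroup $\Gamma\subset \mathrm{SL}_2(\mathbb Z)$ of level $N$ satisfies*

$$\lambda_1(\Gamma\backslash\mathbb H)\ge\frac{975}{4096}+\frac{c}{\log\log(N+16)}.$$

Corollary 2 follows from the Euler product, and holds equally for Hilbert–Maass newforms. For Corollary 3, an exceptional eigenvalue equals $\frac14-\theta(\pi_\infty)^2$ for a cuspidal $\pi$ with $C(\pi)\ll N^2$.

The saving tends slowly to zero as $C(\pi)$ grows. We do not obtain one exponent below $7/64$ that is valid for all $\pi$ simultaneously.

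### The method

Suppose a local factor of a suitable $L$-function of degree $m$ has a pole with real part $\beta$. The method of Duke and Iwaniec [DI], put in adelic form in [BB], averages over twists of conductor about $Q$. It gives

$$N^\beta\ll (NQ)^\varepsilon\big(N/Q+Q^{(m-1)/2}\big),$$

and hence $\beta\le1-2/(m+1)$. All the exponents $\theta_n$ come from this value.

The second term comes from hyper-Kloosterman sums. Their normalized absolute value has mean at most some $\kappa<1$. We make all moduli divisible by one squarefree ideal with $g$ prime factors, and gain $\kappa^g$. Savings of this kind appear in [FM]. Over a fixed field $g=o(\log Q)$, so the gain is not a power of $Q$.

We therefore base change to a field of large degree $d$ in which $k$ small rational primes have bounded residue degree. Then $g\gg dk$ and $\log Q\ll dk\log k$. The field can be chosen so that all losses are $\exp(O(d\sqrt k\log k))$. For large fixed $k$ the gain wins by a power of $Q$, and letting $d\to\infty$ removes all dependence on $v$.

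The idea of using such towers to turn a constant gain per prime into a power comes from OpenAI's disproof of the unit distance conjecture; see [A+]. The towers are built as in Hajir, Maire and Ramakrishna [HMR].

## 2. Standard inputs and a reduction

We identify local representations with their Langlands parameters, and use the following results.

**(a) Rankin–Selberg theory** [JPS, MW, GS, HT]. For unitary cuspidal $\pi,\pi'$, the completed function $\Lambda(s,\pi\times\pi')$ is meromorphic of finite order. It satisfies the functional equation with the local factors of the tensor product of the parameters. Its Euler product converges absolutely for $\Re s>1$. It is entire unless $\pi'\simeq\tilde\pi|\det|^{it}$ for some real $t$. For $\pi'=\tilde\pi$ its only poles are simple poles at $0$ and $1$.

**(b) Quadratic base change** [AC, HT]. It exists for $\mathrm{GL}_n$ and restricts the parameter at every place, so it preserves exponents. The base change of a unitary cuspidal representation is either cuspidal or a sum of two unitary cuspidal representations of $\mathrm{GL}_{n/2}$.

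**(c) Lifts** [GJ, K2, He]. The lifts $A^2\pi=\mathrm{Sym}^2\pi\otimes\omega_\pi^{-1}$ and $A^4\pi=\mathrm{Sym}^4\pi\otimes\omega_\pi^{-2}$ from $\mathrm{GL}_2$, and $\wedge^2$ from $\mathrm{GL}_4$, exist. They have the expected parameter at every place and are isobaric sums of unitary cuspidal representations.

**(d) Conductors.** Conductor exponents satisfy $a(\phi\otimes\phi')\le a(\phi)\dim\phi'+a(\phi')\dim\phi$ [BH]. Under restriction to a finite extension they grow by at most a factor of the ramification index.

**(e) Kloosterman sums.** For $m\ge2$ and a nontrivial additive character $\psi$ of $\mathbb F_q$, put

$$\mathrm{Kl}_m(u)=q^{-(m-1)/2}\sum_{u_1\cdots u_m=u}\psi(u_1+\dots+u_m),\qquad u\in\mathbb F_q^\times.$$

Deligne [D] proved $|\mathrm{Kl}_m(u)|\le m$. Katz [Ka, Chapters 11, 13] proved that, as $q\to\infty$ through odd prime powers, the numbers $(-1)^{m-1}\mathrm{Kl}_m(u)$ are distributed like the trace on $\mathrm{SU}(m)$ for odd $m$ and on $\mathrm{USp}(m)$ for even $m$. On these groups $|\mathrm{tr}|$ is nonconstant and has mean square $1$, so its mean is less than $1$. Hence there is $\kappa_0=\kappa_0(m)<1$ such that

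$$\frac1{q-1}\sum_{u\in\mathbb F_q^\times}|\mathrm{Kl}_m(u)|\le\kappa_0\qquad\text{for all large odd }q. \tag{2.1}$$

Now let $\Pi$ be unitary cuspidal on $\mathrm{GL}_n(\mathbb A_F)$, with local parameters $\phi$. We consider two cases.

* **Case R:** $n\ge2$, $\rho=\phi\otimes\tilde\phi$ and $m=n^2$.
* **Case S:** $n\in\{3,4\}$, or $n=5$ and $\Pi=A^4\pi$. Here $\rho=\mathrm{Sym}^2\phi$ and $m=n(n+1)/2$.

**Proposition 2.1.** *Let $v$ be any place of $F$, and put $\beta=2\theta(\Pi_v)$ and $C=C(\Pi)+16$. In both cases,*

$$\beta\le1-\frac2{m+1}-\frac{c(n,F)}{\log\log C}\qquad\text{with }c(n,F)>0.$$

This implies Theorem 1. For $n\ge5$ use Case R, and for $n=3,4$ use Case S. For $\pi$ on $\mathrm{GL}_2$, we have $\theta(A^4\pi_v)=4\theta(\pi_v)$ and $C(A^4\pi)\ll C(\pi)^{O(1)}$. If $A^4\pi$ is cuspidal, use Case S with $m=15$. Otherwise its constituents have degree at most $4$, and the known bounds give $4\theta(\pi_v)\le9/22<7/16$.

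The rest of the paper proves Proposition 2.1. We may assume $\beta>1-2/(m+1)-c_0$ for a small $c_0=c_0(n)>0$. This has two consequences.

1. *$\Pi$ remains cuspidal in every tower of quadratic extensions.* Otherwise (b) and [LRS, MS] give $\beta\le1-2/((n/2)^2+1)$, while $(n/2)^2<m$.
2. *In Case S, the block of $\Pi_v$ with exponent $-\beta/2$ is a single character.* This is clear for $n=3,5$. If it failed for $n=4$, then $\wedge^2\Pi_v$ would have the exponent $\beta$, forcing $\beta<1/2$.

## 3. The number fields

**Conventions.** The letter $A$ denotes a positive constant that may change at each occurrence. It depends only on $n$ and $F$, as do all implied constants unless otherwise indicated. Put

$$k=\lceil k_0+(\log C)^2\rceil,$$

where $k_0=k_0(n,F)$ is sufficiently large. The constants $A$ do not depend on $k_0$. The degree $d$ below is chosen last, sufficiently large in terms of $\Pi$, $v$ and $k$.

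### 3.1. The tower

Let $p$ be the prime below $v$, with $p=2$ if $v$ is archimedean. Let $T$ consist of the first $t=\lceil3\sqrt k\rceil$ primes that are $3\bmod4$ and do not divide $np$. Put

$$B=2D_F\,\mathrm N\mathfrak f_\Pi\prod_{r\in T}r,$$

where $D_F$ is the absolute discriminant and $\mathfrak f_\Pi$ is the conductor. Then $\log(BC)\ll\sqrt k\log k$.

Let $\ell_0=\ell_0(n)$ be the constant in Lemma 5.1 below. Let $\ell_1,\dots,\ell_k$ be the first $k$ primes that exceed $\ell_0$ and do not divide $pB$. They are at most $k^2$.

**Lemma 3.1.** *There are totally complex fields $K$ of arbitrarily large degree $d=[K:\mathbb Q]$ with the following properties. The extension $K/F$ is a tower of quadratic extensions, and is unramified at the finite places not above $T$. Its local degrees above $p,\ell_1,\dots,\ell_k$ are at most $2$. Finally, $D_K\le B^d$.*

*Proof.* Consider the Galois group of the maximal pro-$2$ extension of $\mathbb Q$ unramified outside $T\cup\{\infty\}$. Its generator rank is $t$. By Shafarevich's bound its relation rank is at most $t+1$ [Ko, Theorems 11.5, 11.8].

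Impose the relations $\mathrm{Frob}_\ell^2=1$ for $\ell=p,\ell_1,\dots,\ell_k$. Squares lie in the Frattini subgroup, so the quotient still has generator rank $t$. It has at most $t+k+2\le t^2/4$ relations. By the Golod–Shafarevich theorem it is infinite.

Take a large finite Galois layer $E$ of the resulting extension that contains $\sqrt{-r}$ for some $r\in T$. It is tamely ramified, so its root discriminant is at most $\prod_{r\in T}r$. The field $K=FE$ has the required properties. ∎

Fix such a field $K$ and one place $w_0\mid v$. Write $\Pi_K$ for the base change, which is cuspidal, and $\omega$ for its central character. For finite $w$, write $\mathcal O_w,\mathfrak p_w,q_w$ for the local ring, its prime, and the size of its residue field. Define

$$H=\exp(d\sqrt k\log k),\qquad \mathfrak m=\ell_1\cdots\ell_k\mathcal O_K,\qquad P=\mathrm N\mathfrak m.$$

The ideal $\mathfrak m$ is squarefree. Let $g$ be its number of prime factors. Then

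$$g\ge\frac{dk}{2[F:\mathbb Q]},\qquad dk\le\log P\le2dk\log k,\qquad \prod_{w\mid\mathfrak m}\frac{q_w}{q_w-1}\le(k+1)^d\le H. \tag{3.1}$$

Factors of size $H^A$ will be harmless. They include $A^d$, $C^d$, $D_K$ and, by (d), the norm of the conductor of $\Pi_K$. By taking $k_0$ large, we may assume that $P$ exceeds any given fixed power of $H$.

There are only finitely many possibilities for $K_{w_0}$. So any constant depending only on the local data at $w_0$ is at most $H$ once $d$ is large.

### 3.2. A supply of prime ideals

**Lemma 3.2.** *There is $A_1=A_1(n,F)$ with the following property. If $Y\ge H^{A_1}$ and $\log Y\le H$, then for some $X\in[Y,Y^A]$ at least $XH^{-A}$ prime ideals of $K$ have norm in $(X,2X]$.*

*Proof.* The function $u(y)=(4\pi d)^{-1/2}\exp(-(\log y)^2/4d)$ has Mellin transform $e^{ds^2}$. Put

$$W(x)=\sum_{\mathfrak a}u(\mathrm N\mathfrak a/x)=\frac1{2\pi i}\int_{(2)}\zeta_K(s)e^{ds^2}x^s\,ds,\qquad \varrho=e^d\operatorname*{Res}_{s=1}\zeta_K(s).$$

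The class number formula and Zimmert's bound $R_K/w_K\gg1$ [Z] give $\varrho\ge H^{-A}$. The functional equation gives $|\zeta_K(-1+it)|\le H^A(1+|t|)^{3d/2}$. Estimating on the lines $\Re s=2$ and $\Re s=-1$, we obtain

$$W(x)\le H^Ax^2,\qquad |W(x)-\varrho x|\le H^A/x.$$

It follows that $W(x)\le H^Ax$ for all $x>0$. If $A_1$ is large, it also follows that $\varrho x/2\le W(x)\le2\varrho x$ for $x\ge Y$.

Take $x=Y^a$, where $a\ge2$ is a large constant. At most $\zeta_K(3/2)x^{3/4}\le3^dx^{3/4}$ ideals have norm at most $\sqrt x$. Hence, with $\Lambda_K$ the von Mangoldt function,

$$\sum_{\mathfrak d}\Lambda_K(\mathfrak d)W(x/\mathrm N\mathfrak d)=\sum_{\mathfrak a}u(\mathrm N\mathfrak a/x)\log\mathrm N\mathfrak a\ge\tfrac18\varrho x\log x.$$

The Hadamard factorization gives $-\zeta_K'/\zeta_K(\sigma)\le(\sigma-1)^{-1}+O(\log D_K+d)$ for $1<\sigma\le2$. Taking $\sigma=1+1/\log Y$, we see that the terms with $\mathrm N\mathfrak d\le Y$ contribute $O(\varrho x\log Y)$ to the left side.

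Proper prime powers of norm greater than $Y$ contribute $O(H^AxY^{-1/4})$. Terms with $\mathrm N\mathfrak d>x^3$ contribute $O(H^Ax^{1/2})$. Both contributions are at most $\varrho x$ if $A_1$ is large.

For large $a$, the remaining terms therefore contribute at least $\varrho x$. Thus

$$\sum_{Y<\mathrm N\mathfrak q\le Y^{3a}}\frac{\log\mathrm N\mathfrak q}{\mathrm N\mathfrak q}\ge H^{-A},$$

the sum being over primes. A dyadic decomposition finishes the proof, since $\log Y\le H$. ∎

### 3.3. Hecke characters

Normalize $d^\times x$ on $K_w^\times$ by $\mathrm{vol}(\mathcal O_w^\times)=1$ at finite places. At complex places write $x=\sqrt y\,e^{i\vartheta}$, so that $|x|_w=y$, and use $d\vartheta\,dy/(2\pi y)$. For a quasi-character $\chi$, define $\Re\chi$ by $|\chi|=|\cdot|^{\Re\chi}$. Locally and globally, put

$$\hat f(\chi)=\int f(x)\chi(x)\,d^\times x,\qquad \|f\|_\sigma=\int|f(x)|\,|x|^\sigma d^\times x,\qquad \chi^*=\chi^{-1}|\cdot|.$$

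Let $\mathcal X_\sigma$ be the set of Hecke quasi-characters with $\Re\chi=\sigma$. It is a countable union of lines $\{\chi|\cdot|^{it}\}$. It carries the measure $d\chi$ dual to the measure on $K^\times\backslash\mathbb A_K^\times$. Fourier inversion gives

$$\sum_{\alpha\in K^\times}f(\alpha)=\int_{\mathcal X_\sigma}\hat f(\chi)\,d\chi, \tag{3.2}$$

provided that $\|f\|_\sigma<\infty$, the periodization of $f$ is continuous, and the right side converges absolutely.

At a complex place, put $\langle\chi_w\rangle=1+|j|+|t|$ when $\chi_w(x)=e^{ij\vartheta}y^{\sigma+it}$.

**Lemma 3.3.** *For each character $\xi$ of $U=\prod_{w<\infty}\mathcal O_w^\times$,*

$$\int_{\chi\in\mathcal X_\sigma,\ \chi|_U=\xi}\ \prod_{w\mid\infty}\langle\chi_w\rangle^{-3}\,d\chi\le A^d.$$

*Proof.* We may take $\sigma=0$. Fix a smooth function $h$ on $\mathbb C^\times$, supported within Euclidean distance $1/2$ of $1$, such that $\hat h\ge0$ on unitary characters and $\hat h(|\cdot|^{it})\ge1$ for $|t|\le1$. A suitable convolution square has these properties.

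Given unitary characters $\chi_w^0$ for $w\mid\infty$, apply (3.2) to

$$f=\xi^{-1}1_U\otimes\bigotimes_{w\mid\infty}(\chi^0_w)^{-1}h.$$

This is legitimate because $f$ is continuous with compact support and $\hat f\ge0$. A contributing $\alpha$ is an algebraic integer with $|\mathrm N(\alpha-1)|<1$, so $\alpha=1$.

Thus the characters with $\chi|_U=\xi$ and $\chi_w=\chi^0_w|\cdot|^{it_w}$, $|t_w|\le1$ for all $w\mid\infty$, form a set of measure at most $h(1)^{d/2}$. Now sum over the $\chi^0_w$ with parameters $(j,t)\in\mathbb Z^2$. ∎

## 4. The $L$-functions over $K$

Use the standard additive character $\psi$ of $\mathbb A_K/K$. Abbreviate $L_w(\chi)=L(0,\rho_w\otimes\chi)$ and $\tilde L_w(\chi)=L(0,\tilde\rho_w\otimes\chi)$, and put

$$\gamma_w(\chi)=\epsilon(0,\rho_w\otimes\chi,\psi_w)\,\tilde L_w(\chi^*)/L_w(\chi).$$

Let $S_0$ consist of $w_0$, the infinite places, and the places dividing $B\mathfrak m$. From now on $S$ is either $S_0$, or $S_0$ together with one more prime. For $\chi$ unramified outside $S$, the partial $L$-functions satisfy

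$$L^S(\chi)=\tilde L^S(\chi^*)\prod_{w\in S}\gamma_w(\chi_w), \tag{4.1}$$

and $L^S(\chi|\cdot|^s)$ is a quotient of entire functions of finite order.

In Case R this is (a). In Case S it follows from (a)–(c) and $\mathrm{Sym}^2\phi=\phi\otimes\phi-\wedge^2\phi$. Indeed, $\wedge^2\phi=\tilde\phi\otimes\det\phi$ for $n=3$, the exterior square is automorphic for $n=4$, and $\wedge^2A^4=A^2\otimes A^4-A^4$ for $n=5$.

Define a list $\mathcal A$ of at most eight unitary cuspidal representations over $K$. It consists of the trivial character, $\Pi_K$, and, in Case S with $n=4$, the constituents of $\wedge^2\Pi_K$.

By [LRS, MS] there is $\eta=\eta(n)\in(0,1/10)$ such that all exponents of $\rho_w$, and of $\Theta_w\otimes\tilde\Theta_w$ for $\Theta\in\mathcal A$, have absolute value at most $1-3\eta$. In particular, $\gamma_w(\chi)$ is holomorphic for $\Re\chi<3\eta$. By unitarity, $\tilde\rho_w\simeq\bar\rho_w$. Put

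$$\sigma_0=1+1/d,\qquad b=1-2\eta,\qquad \Phi(y)=y^{-b}(1+y)^{-2}.$$

### 4.1. A positive majorant

For $w\notin S_0$, let $\lambda_w$ and $\tilde\lambda_w$ be the $\mathcal O_w^\times$-invariant functions supported on $\mathcal O_w$ whose Mellin transforms at unramified characters are $L_w$ and $\tilde L_w$. Their values are the Dirichlet coefficients, and they equal $1$ on units.

For a positive integer $J$, define $\mu_w$ in the same way from the local factors of

$$M^S(\chi)=\prod_{\Theta\in\mathcal A}L^S(0,\Theta\times\tilde\Theta\otimes\chi)^J.$$

**Lemma 4.1.** *For a suitable $J=J(n)$ the following hold.*

1. *We have $|\lambda_w|,|\tilde\lambda_w|\le\mu_w$. In particular, $L^S(\chi)$ and $\tilde L^S(\chi)$ converge absolutely for $\Re\chi>1$.*
2. *If $\Re\chi=\sigma_0$, then $|M^S(\chi)|\le H^A$.*
3. *If the conductor of $\chi$ is a nontrivial divisor of $\mathfrak m$, then $M^S(\chi|\cdot|^s)$ is entire. If also $1-\eta\le\Re\chi\le2$, then $|M^S(\chi)|\le P^A\prod_{w\mid\infty}\langle\chi_w\rangle^A$.*

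*Proof.* (1) Let $z$ be the $j$-th power of the Satake matrix of $\Pi_{K,w}$, and $z_\Theta$ that of $\Theta_w$. It suffices to prove

$$|\mathrm{tr}\,\rho_w(\mathrm{Frob}^j)|\le J\sum_{\Theta\in\mathcal A}|\mathrm{tr}\,z_\Theta|^2\qquad(j\ge1). \tag{4.2}$$

This compares the coefficients of the logarithms of the Euler factors, and exponentiating gives (1).

In Case R the left side is $|\mathrm{tr}\,z|^2$. In Case S it is at most $mR^2$, where $R\ge1$ is the spectral radius of $z$. The moduli of the eigenvalues of $z$ are symmetric under inversion.

* If $n=3$, then $|\mathrm{tr}\,z|\ge R-2$.
* If $n=5$, the moduli are $R^{\pm1},R^{\pm1/2},1$. So $|\mathrm{tr}\,z|\ge R-\sqrt R-3$.
* If $n=4$, the moduli are $R^{\pm1},r^{\pm1}$ with $1\le r\le R$. If $r\le R/2$, then $|\mathrm{tr}\,z|\ge R/2-2$. Otherwise $|\mathrm{tr}\wedge^2z|\ge R^2/2-6$.

Each case gives (4.2).

(2) and (3). Let $\chi$ be trivial, or unitary with conductor as in (3). Put $Z=H$ in the first case and $Z=P\prod_{w\mid\infty}\langle\chi_w\rangle$ in the second. Let $L(s)$ be the finite part of $\Lambda(s,\Theta\times\tilde\Theta\otimes\chi)$. In the second case $L$ is entire, because $\chi$ ramifies at a place where $\Theta$ does not.

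The conductor of $L$, including the discriminant, is at most $Z^A$. Its gamma shifts at $w$ are $O(C+\langle\chi_w\rangle)$. The Euler product, the functional equation and $\Gamma(s+1)=s\Gamma(s)$ give

$$|L(3+it)|\le A^d,\qquad |L(-2+it)|\le Z^A(1+|t|)^{Ad}.$$

Apply Phragmén–Lindelöf to $e^{ds^2}L(s)$, multiplied by $s(s-1)$ if $\chi$ is trivial. This function is bounded by $Z^A$ on $-2\le\Re s\le3$.

For $\Re s\ge1-\eta$, each inverse Euler factor is $O(1)$. Since $S$ has $O(\log P)$ places, this proves (3). For trivial $\chi$ we get $L(\sigma_0)\le dH^A\le H^A$. Here the unramified Euler factors are at least $1$, and only $O(\log H)$ places divide $B$. As $\mu_w\ge0$, this proves (2). ∎

The next lemma says that the majorant is well distributed modulo $\mathfrak m$. Its first term loses nothing at the primes dividing $\mathfrak m$, which is essential.

**Lemma 4.2.** *Let $h_S=\bigotimes_{w\in S}h_w$, with $h_w\ge0$ and $\|h_w\|_\sigma<\infty$ for $1-\eta\le\sigma\le2$. Suppose that:*

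* *for $w\mid\infty$, $h_w$ is a multiple of $\Phi(|x|_w/y_w)$ for some $y_w>0$;*
* *for $w\mid\mathfrak m$, $h_w$ is invariant under $1+\mathfrak p_w$;*
* *for the other $w\in S$, $h_w$ is invariant under $\mathcal O_w^\times$.*

*Put $h=h_S\otimes\bigotimes_{w\notin S}\mu_w$. Then there is $A_0=A_0(n,F)\ge1$ such that*

$$\sum_{\alpha\in K^\times}h(\alpha)\le H^{A_0}\|h_S\|_{\sigma_0}+P^{A_0}\|h_S\|_{1-\eta}.$$

*Proof.* We have $\|h\|_{\sigma_0}<\infty$, and $h$ changes by a bounded factor under translation by a small neighbourhood of $1$. So its periodization converges locally uniformly.

The Mellin transform of $\Phi$ is $\Gamma(s-b)\Gamma(2+b-s)$. Therefore

$$|\hat h_S(\chi)|\le A^d\|h_S\|_\sigma\prod_{w\mid\infty}e^{-\langle\chi_w\rangle}\qquad(\Re\chi=\sigma\in[1-\eta,2]).$$

By (3.2), the sum equals the integral of $\hat h_S(\chi)M^S(\chi)$ over those $\chi\in\mathcal X_{\sigma_0}$ whose conductor divides $\mathfrak m$.

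The characters with $\chi|_U=1$ give the first term, by Lemmas 3.3 and 4.1(2). There are at most $P$ other possibilities for $\chi|_U$. For these, move each line of integration to $\Re\chi=1-\eta$ and apply Lemmas 3.3 and 4.1(3). ∎

### 4.2. The zeros forced by the place $w_0$

Define a quasi-character $\nu$ of $K_{w_0}^\times$ as follows. In Case R let $\nu=|\cdot|^\beta$. In Case S, $\Pi_{K,w_0}$ has a one-dimensional block $\tau|\cdot|^{-\beta/2}$, and we let $\nu=\tau^{-2}|\cdot|^\beta$.

In both cases $\Re\nu=\beta$, and $\nu^{-1}$ is a direct summand of $\rho_{w_0}$. So $L_{w_0}$ has a pole at $\nu$.

**Lemma 4.3.** *Let $\chi$ be a unitary Hecke character unramified outside $S$. Suppose that $\chi^n$ (Case R) or $\chi^n\omega^2$ (Case S) is ramified at some finite place. Then $L(s)=L^S(\chi|\cdot|^s)$ is entire, and $L(s_0)=0$ whenever $\chi_{w_0}|\cdot|^{s_0}=\nu$.*

*Proof.* In Case R the completed $L$-function is entire by (a). Dividing it by the local factors at $S$ proves both claims.

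In Case S, holomorphy is a theorem of Takeda [T]. We derive both claims from the Langlands–Shahidi method [S1, S2], so as to include ramified and archimedean $w_0$.

Realize $L(s)$ on the Siegel Levi subgroup $\mathrm{GL}_n\times\mathrm{GL}_1$ of $\mathrm{GSpin}_{2n+1}$. On vectors spherical outside $S$, the global intertwining operator is

$$I(s)=\frac{L(s)}{L(s+1)}\bigotimes_{w\in S}I_w(s).$$

Comparing central characters shows that $\Pi_K\not\simeq\tilde\Pi_K\otimes\chi^{-1}|\cdot|^{it}$ for all real $t$. Hence $I(s)$ is holomorphic for $\Re s\ge0$, by [K1, Proposition 2.1]; see also [KS, §2].

No local operator $I_w(s)$ vanishes at any $s$, and $L(s+1)$ is holomorphic for $\Re s>0$. So in this half-plane $L(s)$ is holomorphic, and vanishes wherever $I_{w_0}(s)$ has a pole. The same holomorphy holds for the contragredient. Then (4.1) shows that $L$ is entire.

It remains to show that $I_{w_0}$ has a pole at $s_0$. Write $\Pi_{K,w_0}$ as a fully induced representation whose last block is $\tau|\cdot|^{-\beta/2}$, and induce in stages. Let $\sigma_1,\dots,\sigma_n$ be the exponents, listed with multiplicity. Then $\sigma_n=-\beta/2<\sigma_i$ for $i<n$.

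The roots in the Siegel radical are $e_i$ and $e_i+e_j$. Their exponents are $\Re s+2\sigma_i$ and $\Re s+\sigma_i+\sigma_j$. At $\Re s=\beta$ all of these are positive, except the one for the simple root $e_n$.

Factor $I_{w_0}=I'I''$, where $I''$ is the rank-one operator for $e_n$. Near $s_0$ the operator $I'$ is given by an absolutely convergent integral, so it is holomorphic and nonzero. The operator $I''$ is induced from the $\mathrm{SL}_2$ operator for the character $\tau^2\chi_{w_0}|\cdot|^{s-\beta}$. This character is trivial at $s_0$. So $I''$ has a simple pole there, whose residue is a nonzero scalar. Hence $I_{w_0}$ has a pole at $s_0$. ∎

## 5. Local test functions

For each $w\in S$ we choose a function $f_w$ on $K_w^\times$ with $f_w(1)=1$. We also construct a dual function $\tilde f_w$ satisfying

$$\widehat{\tilde f_w}(\chi^*)=\gamma_w(\chi)\hat f_w(\chi)\qquad(1-\eta\le\Re\chi^*\le2), \tag{5.1}$$

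where $\hat f_w$ is continued meromorphically if necessary. All norm estimates below are for $1-\eta\le\sigma\le2$.

### 5.1. Places dividing $\mathfrak m$, and the extra prime

Take $f_w=1_{1+\mathfrak p_w}$, so that $\|f_w\|_\sigma=1/(q_w-1)$.

**Lemma 5.1.** *Write $q=q_w$. There is a solution $\tilde f_w$ of (5.1) that is invariant under $1+\mathfrak p_w$. It has an $\mathcal O_w^\times$-invariant majorant $h_w$ with $\|h_w\|_\sigma\ll q^{m(\sigma-1/2)-1/2}$. Moreover, there are $\kappa\in[1/2,1)$ and $\ell_0$, depending only on $n$, such that for odd $q>\ell_0$,*

$$\|\tilde f_w\|_\sigma\le\kappa\,q^{m(\sigma-1/2)-1/2}.$$

*Proof.* Here $\rho_w$ and $\psi_w$ are unramified. Let $\varpi$ be a uniformizer, let $z_1,\dots,z_m$ be the Satake parameters of $\rho_w$, and put $\Delta=\prod z_j$. Then $|\Delta|=1$.

We have $\hat f_w(\chi)=1/(q-1)$ if $\chi$ is trivial on $1+\mathfrak p_w$, and $\hat f_w(\chi)=0$ otherwise. If $\chi$ has conductor $\mathfrak p_w$, then

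$$\gamma_w(\chi)=\Delta\,\chi(\varpi)^m\Big(\sum_{u\in\mathbb F_q^\times}\chi^{-1}(u)\psi_w(u/\varpi)\Big)^m.$$

For these $\chi$, equation (5.1) is satisfied by the function $f^\sharp$ supported on $\varpi^{-m}\mathcal O_w^\times$ and given by

$$f^\sharp(\varpi^{-m}u)=\Delta\,q^{-(m+1)/2}\,\mathrm{Kl}_m(u).$$

To cover unramified $\chi$, set $\tilde f_w=f^\sharp+r$, where $r$ is $\mathcal O_w^\times$-invariant and

$$\hat r(|\cdot|^s)=\frac1{q-1}\Big(\prod_{j=1}^m\frac{1-z_jq^{s-1}}{1-z_j^{-1}q^{-s}}-\Delta(-q^{s-1})^m\Big).$$

Expand this as a Laurent series in $q^{-s}$. Since $|z_j|^{-1}q^{-\sigma}\le2^{-2\eta}$, we get

$$\|r\|_\sigma\ll q^{-1}\prod_j(1+|z_j|q^{\sigma-1}).$$

The moduli $|z_j|$ either equal $1$ or occur in pairs $q^{\pm a}$ with $0<a\le\sigma$. A modulus $1$ contributes a factor at most $2q^{\sigma-1/2}$. A pair contributes at most $4q^{2\sigma-1}$. Therefore $\|r\|_\sigma\ll q^{m(\sigma-1/2)-1}$. On the other hand,

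$$\|f^\sharp\|_\sigma=q^{m(\sigma-1/2)-1/2}\cdot\frac1{q-1}\sum_u|\mathrm{Kl}_m(u)|.$$

Deligne's bound gives the majorant, and (2.1) gives the last assertion. ∎

### 5.2. Places $w\mid B$ other than $w_0$

Choose a character $\xi_w$ of $\mathcal O_w^\times$ such that $\xi_w^{-1}$ does not occur in the restriction of $\rho_w$ to inertia. This excludes at most $m$ characters.

At one place above $T$, require also that $\xi_w^n$ (Case R) or $\xi_w^n\omega_w^2$ (Case S) is nontrivial on $\mathcal O_w^\times$. This excludes at most $n$ more characters, since that place does not divide $n$. So all the $\xi_w$ can be chosen with conductor exponent $O(1)$.

Take $f_w=\xi_w^{-1}1_{\mathcal O_w^\times}$. Then $\hat f_w$ is the indicator function of the set of $\chi$ extending $\xi_w$. For these $\chi$, both local $L$-factors in $\gamma_w(\chi)$ equal $1$. Thus $\gamma_w(\chi)$ is $\chi(\varpi)^{e_w}$ times a constant of modulus $q_w^{e_w/2}$, where

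$$e_w=a(\rho_w\otimes\chi)+m\,\mathrm{ord}_w(\text{different of }K).$$

So $\tilde f_w$ is supported on $\varpi^{-e_w}\mathcal O_w^\times$, where it has constant modulus $q_w^{-e_w/2}$. By (d),

$$\prod_{w\mid B,\ w\ne w_0}\|\tilde f_w\|_\sigma=\prod_{w\mid B,\ w\ne w_0} q_w^{e_w(\sigma-1/2)}\le H^A. \tag{5.2}$$

### 5.3. Infinite places other than $w_0$

Fix a smooth function $V$ supported in $[1/2,2]$ with $V(1)=1$. Take $f_w(x)=V(|x|_w)$. Up to a constant of modulus $1$,

$$\gamma_w(|\cdot|^{1-s})=\prod_{j=1}^m\frac{\Gamma_{\mathbb C}(s+\bar u_j)}{\Gamma_{\mathbb C}(1-s+u_j)},\qquad \Re u_j\ge-1+3\eta,\quad u_j\ll C.$$

Stirling's formula gives $\Gamma(z)/\Gamma(z-a)\ll(1+|z|)^5$ for $\Re z\ge\eta$ and $0\le a\le5$. Hence the product is $O((C+|s|)^A)$ for $b\le\Re s\le b+2$.

Define $\tilde f_w$ by Mellin inversion of (5.1), and estimate on the lines $\Re s=b$ and $\Re s=b+2$. This gives

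$$|f_w(x)|+|\tilde f_w(x)|\ll C^A\,\Phi(|x|_w). \tag{5.3}$$

### 5.4. The place $w_0$

Fix a smooth function $V_0$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $f^1(x)=\nu^{-1}(x)V_0(|x|)$.

The transform $\hat f^1(\chi)$ vanishes unless $\chi=\nu|\cdot|^s$. There it equals $(1-q_{w_0}^{-s})^{-1}$ if $w_0$ is finite, and $\int_0^\infty V_0(y)y^{s-1}dy$ if $w_0$ is complex. Its only pole is a simple pole at $\chi=\nu$. In the complex case it decays rapidly in vertical strips.

The pole is cancelled by the zero of $1/L_{w_0}$. So $\gamma_{w_0}\hat f^1$ is holomorphic for $\Re\chi^*>1-3\eta$. Mellin inversion on $\Re\chi^*=b$ and $\Re\chi^*=b+2$ gives a dual function with $\tilde f^1(x)\ll_{\Pi,v}\Phi(|x|)$. Since $\beta\le b$, the same bound holds for $f^1$.

For $y\in K_{w_0}^\times$ with $N=|y|\ge1$, define

$$f_{w_0}(x)=\nu^{-1}(y)f^1(x/y),\qquad \tilde f_{w_0}(x)=\nu^{-1}(y)\,N\,\tilde f^1(xy).$$

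Then $f_{w_0}(1)=1$ and (5.1) holds. For large $d$,

$$|f_{w_0}(x)|\le HN^{-\beta}\Phi(|x|/N),\qquad |\tilde f_{w_0}(x)|\le HN^{1-\beta}\Phi(N|x|). \tag{5.4}$$

The $\sigma$-norms of these two majorants are at most $H^AN^{\sigma-\beta}$ and $H^AN^{1-\sigma-\beta}$.

## 6. Proof of Proposition 2.1

### Step 1. Parameters

Apply Lemma 3.2 with $Y=P^{A_0/\eta}$, and discard the $O(\log P)$ primes in $S_0$. We obtain $X$ and a set $\mathcal Q$ of primes outside $S_0$, with norms in $(X,2X]$, such that

$$P^{A_0/\eta}\le X\le P^A,\qquad |\mathcal Q|\ge XH^{-A}.$$

Put

$$Q=PX,\qquad G=\kappa^{-g},\qquad N_0=Q^{(m+1)/2}/G.$$

By (3.1),

$$G\le P,\qquad \log G\gg dk,\qquad \log Q\ll dk\log k. \tag{6.1}$$

Choose $N\in|K_{w_0}^\times|$ with $N_0\le N\le HN_0$. Both $N$ and $Q^m/N$ lie in $[X,Q^m]$. If $Z$ denotes either of them, then for large $d$,

$$Z^{\sigma_0-1}\le e^{Ak\log k}\le H,\qquad P^{A_0}Z^{-\eta}\le1. \tag{6.2}$$

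### Step 2. The summation formula

For $\mathfrak q\in\mathcal Q$, take $S=S_0\cup\{\mathfrak q\}$ and define

$$f^{\mathfrak q}=\bigotimes_{w\in S}f_w\otimes\bigotimes_{w\notin S}\lambda_w,\qquad \tilde f^{\mathfrak q}=\bigotimes_{w\in S}\tilde f_w\otimes\bigotimes_{w\notin S}\tilde\lambda_w.$$

We claim that

$$\sum_{\alpha\in K^\times}f^{\mathfrak q}(\alpha)=\sum_{\alpha\in K^\times}\tilde f^{\mathfrak q}(\alpha). \tag{6.3}$$

Both functions are continuous and have majorants of the type in Lemma 4.2. Their transforms decay rapidly in the archimedean parameters. So (3.2) applies to both with $\sigma=2$. The transform of $f^{\mathfrak q}$ is

$$\Psi(\chi)=L^S(\chi)\prod_{w\in S}\hat f_w(\chi_w)$$

for $\chi$ unramified outside $S$, and is zero otherwise.

By the choice of the $\xi_w$, Lemma 4.3 applies to every family $\chi|\cdot|^s$ on which $\Psi$ is not identically zero. The zeros it provides cancel the poles of $\hat f_{w_0}$. Thus $\Psi$ is entire and of finite order on each family.

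By (4.1) and (5.1), for $\Re\chi=-1$ the value $\Psi(\chi)$ is the transform of $\tilde f^{\mathfrak q}$ at $\chi^*$. So $\Psi$ decays rapidly on both $\Re\chi=2$ and $\Re\chi=-1$. By Phragmén–Lindelöf we may move each line of integration from the first to the second. This proves (6.3).

The term $\alpha=1$ on the left of (6.3) equals $1$. Summing over $\mathfrak q$ gives

$$|\mathcal Q|\le\sum_{\mathfrak q\in\mathcal Q}\sum_{\alpha\ne1}|f^{\mathfrak q}(\alpha)|+\sum_{\mathfrak q\in\mathcal Q}\sum_\alpha|\tilde f^{\mathfrak q}(\alpha)|. \tag{6.4}$$

### Step 3. The first sum

Define $f^0$ like $f^{\mathfrak q}$, but with $S=S_0$. Then $f^{\mathfrak q}(\alpha)=f^0(\alpha)$ if $\alpha\equiv1\pmod{\mathfrak q}$, and $f^{\mathfrak q}(\alpha)=0$ otherwise.

Suppose that $\alpha\ne1$ and $f^0(\alpha)\ne0$. Then $|\alpha-1|_{w_0}\le6N$. At the other places, $|\alpha-1|_w\le1$ if $w$ is finite and $|\alpha-1|_w\le6$ if $w$ is infinite.

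By the product formula, the product of the norms of the $\mathfrak q\in\mathcal Q$ dividing $\alpha-1$ is at most $6^dN\le X^A$. So there are $O(1)$ such $\mathfrak q$. This is the device of Duke and Iwaniec.

By §5 and (3.1), $f^0$ has a majorant as in Lemma 4.2 with

$$\|h_{S_0}\|_\sigma\le H^A\,\frac{N^{1-\beta}}P\,N^{\sigma-1}.$$

Lemma 4.2 and (6.2) now give

$$\sum_{\mathfrak q\in\mathcal Q}\sum_{\alpha\ne1}|f^{\mathfrak q}(\alpha)|\ll\sum_\alpha|f^0(\alpha)|\le H^A\,\frac{N^{1-\beta}}P. \tag{6.5}$$

### Step 4. The dual sum

To majorize $\tilde f^{\mathfrak q}$, take $h_w=|\tilde f_w|$ at each of the $g$ places dividing $\mathfrak m$. By Lemma 5.1, each of these places gains a factor $\kappa$. At $\mathfrak q$ use the $\mathcal O_w^\times$-invariant majorant from the same lemma. At the remaining places of $S$ use (5.2)–(5.4). The result is

$$\|h_S\|_\sigma\le H^A\kappa^gN^{1-\sigma-\beta}Q^{m(\sigma-1/2)-1/2}=H^A\,\frac{Q^{(m-1)/2}}{GN^\beta}\Big(\frac{Q^m}N\Big)^{\sigma-1}.$$

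Lemma 4.2 and (6.2) give

$$\sum_\alpha|\tilde f^{\mathfrak q}(\alpha)|\le H^A\,\frac{Q^{(m-1)/2}}{GN^\beta}. \tag{6.6}$$

### Step 5. Conclusion

Insert (6.5) and (6.6) into (6.4), and use $|\mathcal Q|\ge XH^{-A}$. We obtain

$$N^\beta\le H^A\Big(\frac NQ+\frac{Q^{(m-1)/2}}G\Big).$$

The second term in the bracket is $N_0/Q\le N/Q$. Hence $Q\le H^AN_0^{1-\beta}$. Since $Q=(GN_0)^{2/(m+1)}$, this says

$$\Big(1-\frac2{m+1}-\beta\Big)\log N_0\ \ge\ \frac2{m+1}\log G-A\,d\sqrt k\log k.$$

By (6.1), the right side is $\gg dk$ once $k_0$ is large enough in terms of $n$ and $F$. Also $0<\log N_0\ll dk\log k$. Therefore

$$1-\frac2{m+1}-\beta\ \gg\ \frac1{\log k}\ \gg\ \frac1{\log\log C}.$$

The field $K$ depended on $v$, but $k$ and the implied constants do not. This proves Proposition 2.1, and with it Theorem 1. ∎
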